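\documentclass{article}
\usepackage{amssymb}
\usepackage{amsmath}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}

\begin{document}

\title{A uniform spectral gap for Nielsen transformations on compact connected groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $G$ be a compact connected group and let $n\geq 3$. We prove that $\Aut(F_n)$ acts on $G^n$ with a spectral gap, bounded below independently of $G$. For $n\geq 4$ this is a consequence of property (T). The new case is $n=3$, where property (T) fails. The proof is elementary and covers all $n\geq 3$.
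\end{abstract}

\section{Introduction}

Let $G$ be a compact group with Haar probability measure $\mu$ and let $F_n$ be the free group of rank $n$. The group $\Aut(F_n)$ acts on $\mathrm{Hom}(F_n,G)=G^n$ and preserves $\mu^n$. For $i\neq j$ let $N_{ij}$ be the \emph{Nielsen transformation} of $G^n$ that replaces the coordinate $x_i$ by $x_jx_i$ and keeps the others. It is induced by an automorphism of $F_n$.

Let $L^2_0(G^n)$ be the space of square integrable functions of mean zero. The action has a \emph{spectral gap} if no sequence of unit vectors in $L^2_0(G^n)$ is asymptotically fixed by every element of $\Aut(F_n)$. This is a strong form of ergodicity.

For a connected Lie group $G$ and $n\geq 3$ the action is ergodic. Goldman \cite{goldman} proved this for the character variety of $\mathrm{SU}(2)$, and Gelander \cite{gelander} proved it in general. The problem of whether there is also a spectral gap arose with these results (see Fisher \cite{fisher} and Lubotzky's survey \cite{lubotzky}). We solve it, with a bound that does not depend on the group.

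\begin{theorem}
\label{main} There is an absolute constant $\varepsilon>0$ such that for every compact connected group $G$, every $n\geq 3$ and every $f\in L^2_0(G^n)$ we have
\begin{equation*}
\frac{1}{n(n-1)}\sum_{i\neq j}\Vert f\circ N_{ij}-f\Vert^2\geq \frac{\varepsilon}{n}\Vert f\Vert^2 .
\end{equation*}
In particular, $\Aut(F_3)$ acts on $G^3$ with a spectral gap, and so does $\mathrm{Out}(F_3)$ on the character variety $G^3/G$.
\end{theorem}

Functions of a single coordinate show that the order $1/n$ is best possible. The condition $n\geq 3$ is needed, since for $n=2$ the conjugacy class of the commutator is preserved up to inversion. Theorem \ref{general} below extends the result to disconnected groups and to arbitrary unitary coefficients.

Lubotzky and Pak \cite{lubpak} observed that estimates of this kind would follow from property (T) for $\Aut(F_n)$. Property (T) has since been established, by computer assisted proofs, for $n=5$ by Kaluba, Nowak and Ozawa \cite{kno}, for $n\geq 6$ by Kaluba, Kielak and Nowak \cite{kkn}, and for $n=4$ by Nitsche \cite{nitsche}. Together with ergodicity, this gives a gap independent of $G$ for each $n\geq 4$. That route is closed for $n=3$, because $\Aut(F_3)$ does not have property (T) \cite{mccool}. It even has a subgroup of finite index mapping onto a non-abelian free group \cite{grunlub}. The approach of Gamburd and Pak \cite{gampak} starts instead from expansion in $G$ itself. But already for $\mathrm{SU}(2)$ it is an open conjecture that a random pair has a spectral gap on $L^2(G)$ \cite{gjs}. The recent papers \cite{cdm} and \cite{orbits} concern orbit closures and invariant measures. To our knowledge, the case $n=3$ of Theorem \ref{main} is new even for the single group $\mathrm{SU}(2)$.

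We use neither property (T) nor the ergodicity theorem, so the proof also gives the latter. Like the classical argument for tori (see Burger \cite{burger}), it divides the frequencies according to which coordinate is largest. The main point is an exact formula for the average change of the Laplacian in two coordinates when the third one is multiplied by them. The formula contains a positive drift, which prevents an almost invariant function from having much mass where the third frequency dominates. Growth of frequencies is also the source of the spectral estimates of DeWitt and Dolgopyat \cite{dd} for random diffeomorphisms of a fixed manifold. In our formula the dimension does not appear, and this makes the bound uniform.

One consequence is a solution of the Ruziewicz problem for these actions.

\begin{corollary}
\label{mean} Let $G$ be a compact connected group and let $n\geq 3$. Then the Haar integral is the only $\Aut(F_n)$-invariant mean on $L^\infty(G^n)$.
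\end{corollary}

One may wonder what happens for finite groups. Our method needs a Lie algebra and says nothing about them. Nor does it decide the conjecture of \cite{gjs}, although Proposition \ref{accumulator} gives a version in which the generators are allowed to move.

\bigskip

In Section \ref{gradsec} we fix notation and compute how Nielsen transformations act on gradients. Section \ref{domsec} treats the frequencies with a dominant third coordinate and contains the heart of the argument. Theorem \ref{main} is deduced in Section \ref{gapsec}. Corollary \ref{mean} and the consequences for random walks are proved in Section \ref{appsec}.

\section{Gradients on compact groups \label{gradsec}}

In this section $G$ is a compact Lie group, not necessarily connected. Fix an $\Ad(G)$-invariant inner product on its Lie algebra $\g$. We write the points of $G^3$ as $(a,b,c)$.

By the Peter--Weyl theorem, $L^2(G^3)$ is the orthogonal sum of finite dimensional subspaces that we call \emph{blocks}. There is one for each triple of irreducible representations of $G$, spanned by the products of their matrix coefficients. Let $\cP$ be the linear span of the blocks. It is an algebra, and it is invariant under the Nielsen transformations and their inverses.

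Let $x$ be one of the three coordinates. The \emph{left and right gradients} of $f\in\cP$ are the functions $L_xf,R_xf\in L^2(G^3;\g_{\mathbb C})$ given by
\begin{eqnarray*}
\langle L_xf,e\rangle &=&\tfrac{d}{dt}\big|_{t=0}f(\ldots,\exp(te)x,\ldots),\\
\langle R_xf,e\rangle &=&\tfrac{d}{dt}\big|_{t=0}f(\ldots,x\exp(te),\ldots)\qquad (e\in\g).
\end{eqnarray*}
We have $L_xf=\Ad(x)R_xf$. The components of $L_x$ and $R_x$ in an orthonormal basis of $\g$ are skew-symmetric operators that preserve every block. The \emph{Laplacian}
\begin{equation*}
\Delta_x=L_x^*L_x=R_x^*R_x
\end{equation*}
is the Casimir operator in the coordinate $x$. By Schur's lemma it acts on each block as a non-negative scalar. This scalar is zero exactly when the corresponding representation is trivial on the identity component $G^0$.

Let $F$ be the free group on the letters $a,b$ and let $S=\{a,a^{-1},b,b^{-1}\}$. We regard a word $w\in F$ as a function of the first two coordinates. The formula
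\begin{equation*}
(U_wf)(a,b,c)=f(a,b,w^{-1}c)
\end{equation*}
defines a unitary representation of $F$ on $L^2(G^3)$, and also on $L^2(G^3;\g_{\mathbb C})$. On the latter space $F$ has a second unitary representation, the pointwise multiplication by $\Ad(w)$. The two commute, since $w$ does not depend on $c$.

Let
\begin{equation*}
D_{a^{-1}}=L_a,\quad D_a=-R_a,\quad D_{b^{-1}}=L_b,\quad D_b=-R_b
\end{equation*}
and let
\begin{equation}
Z=L_c+\sum_{s\in S}D_s=L_c+(\Ad(a)-1)R_a+(\Ad(b)-1)R_b .  \label{Z}
\end{equation}

\begin{lemma}
\label{commute} For all $w\in F$ we have
\begin{equation*}
L_cU_w=\Ad(w)U_wL_c\quad\text{and}\quad ZU_w=U_wZ .
\end{equation*}
In particular, $U_w$ commutes with $\Delta_c$ and with $Z^*Z$.
\end{lemma}

\noindent \textbf{Proof.} The first identity follows from $w^{-1}\exp(te)c=\exp(t\Ad(w^{-1})e)w^{-1}c$. For the second, note that $Z$ is the derivative of the action
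\begin{equation*}
g\cdot(a,b,c)=(gag^{-1},gbg^{-1},gc)
\end{equation*}
of $G$ on $G^3$. This action commutes with $(a,b,c)\mapsto(a,b,w^{-1}c)$. $\square$

\bigskip

Put $E=\Delta_a+\Delta_b$ and $E_s=U_s^*EU_s$ for $s\in S$. The next lemma says that each $E_s$ is close to $E$, and computes the sum of the differences.

\begin{lemma}
\label{drift} The operator $E_s$ preserves every block. If $E$ and $\Delta_c$ act on a block as the scalars $\lambda$ and $\gamma$, then every eigenvalue $\lambda'$ of $E_s$ on this block satisfies $|\sqrt{\lambda'}-\sqrt{\lambda}|\leq\sqrt{\gamma}$. Moreover, on $\cP$ we have
\begin{equation*}
\sum_{s\in S}(E_s-E)=2\Delta_c+Z^*L_c+L_c^*Z .
\end{equation*}
\end{lemma}

\noindent \textbf{Proof.} Differentiating $f(a,b,ac)$ and $f(a,b,a^{-1}c)$ in the variable $a$ gives
\begin{equation*}
L_aU_{a^{-1}}=U_{a^{-1}}(L_a+L_c)\quad\text{and}\quad R_aU_a=U_a(R_a-L_c).
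\end{equation*}
Also, $U_a$ commutes with $L_b$. So for $s=a^{\pm1}$ and $f\in\cP$ we have
\begin{eqnarray*}
\langle E_sf,f\rangle &=&\Vert D_sf+L_cf\Vert^2+\Vert L_bf\Vert^2,\\
\langle Ef,f\rangle &=&\Vert D_sf\Vert^2+\Vert L_bf\Vert^2 .
\end{eqnarray*}
The same holds with $a$ and $b$ exchanged. By polarization,
\begin{equation}
E_s-E=D_s^*L_c+L_c^*D_s+\Delta_c\qquad(s\in S),  \label{onestep}
\end{equation}
so $E_s$ preserves the blocks. By the triangle inequality, $\langle E_sf,f\rangle^{1/2}$ and $\langle Ef,f\rangle^{1/2}$ differ by at most $\Vert L_cf\Vert$. Taking $f$ to be an eigenvector gives the bound on $\lambda'$. Finally, we add up (\ref{onestep}) over the four elements of $S$ and substitute $\sum_sD_s=Z-L_c$. $\square$

\bigskip

We now pass to a subspace on which $Z$ is controlled by $L_c$. The operator $Z^*Z$ preserves the blocks, so it commutes with $E$ and $\Delta_c$. Let $\cP'$ be the span of those common eigenvectors of $\Delta_c$ and $Z^*Z$ in $\cP$ whose respective eigenvalues $\gamma$ and $\kappa$ satisfy
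\begin{equation*}
\gamma>0\quad\text{and}\quad\kappa\leq25\gamma .
\end{equation*}
Let $\cH'$ be the closure of $\cP'$. By Lemma \ref{commute}, $\cP'$ is invariant under $U_w$, $E$ and $E_s$. On $\cP'$ define
\begin{equation*}
X=E\Delta_c^{-1},\quad X_s=U_s^*XU_s,\quad \xi=L_c\Delta_c^{-1/2},\quad \zeta=Z\Delta_c^{-1/2}.
\end{equation*}
The maps $\xi$ and $\zeta$ extend to bounded operators from $\cH'$ to $L^2(G^3;\g_{\mathbb C})$. For $K\geq1$ let $p_K$ be the orthogonal projection onto the closed span of the eigenvectors of $X$ with eigenvalue at most $K$. The two lemmas translate into the following four facts.

\begin{itemize}
\item[(A)] The operator $\xi$ is an isometry and $\Vert\zeta\Vert\leq5$.

\item[(B)] For all $w\in F$ we have $U_w^*\zeta^*\xi U_w=\zeta^*\Ad(w)\xi$.

\item[(C)] For each $s\in S$ the space $\cP'$ has an orthonormal basis of common eigenvectors of $X$ and $X_s$. Their eigenvalues $x$ and $y$ satisfy $|\sqrt{y}-\sqrt{x}|\leq1$.

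\item[(D)] On $\cP'$, the sum $\sum_{s\in S}(X_s-X)$ agrees with the bounded operator
\begin{equation*}
B=2+\zeta^*\xi+\xi^*\zeta .
\end{equation*}
\end{itemize}

Let us say that $c$ is \emph{dominant} on a block if on this block $\Delta_c>0$ and $\Delta_c\geq\max(\Delta_a,\Delta_b)$. Let $q$ be the orthogonal projection onto the sum of these blocks. On such a block each of the five terms $L_c$ and $D_s$ in (\ref{Z}) has norm at most $\Delta_c^{1/2}$, and $E\leq2\Delta_c$. Hence the block lies in $\cP'$, and
\begin{equation}
q\leq p_2 .  \label{qp}
\end{equation}

\section{The case of a dominant coordinate \label{domsec}}

Our goal here is to show that a vector which is almost fixed by $U_a$ and $U_b$ is almost killed by $q$. It helps to think of $\sqrt X$ as the position of a random walk on the half line. By (C) its steps are bounded, and by (D) the drift of $X$ is $B/4$. We show that $B$ would have average at least $2$ in a stationary regime. A Lyapunov function, as in Lamperti's criteria for Markov chains \cite{lamperti}, then shows that there is no such regime. Stationary distributions are replaced by invariant states, as in Bekka's theory of amenable representations \cite{bekka}.

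\bigskip

To obtain uniform bounds, we work with a sequence $G_1,G_2,\ldots$ of compact Lie groups. Let $\cH=\bigoplus_kL^2(G_k^3)$. In the next three lemmas, every space and operator of Section \ref{gradsec} stands for its direct sum over $k$, with the algebraic direct sum in the case of $\cP'$. The facts (A)--(D) and (\ref{qp}) remain true, since their constants do not depend on the group.

A \emph{state} on a Hilbert space is a positive linear functional $\omega$ on the algebra of its bounded operators with $\omega(1)=1$. A state on $\cH$ or $\cH'$ is \emph{invariant} if $\omega(U_w^*TU_w)=\omega(T)$ for all $T$ and all $w\in F$. It is \emph{tight} if $\omega(p_K)\to1$ as $K\to\infty$. If $p\leq p'$ are projections, then the Cauchy--Schwarz inequality gives
\begin{equation}
|\omega(p'Tp')-\omega(pTp)|\leq2\Vert T\Vert\,\omega(p'-p)^{1/2}.  \label{cs}
\end{equation}

\begin{lemma}
\label{tight} If $\cH$ has an invariant state $\omega$ with $\omega(q)>0$, then $\cH'$ has a tight invariant state.
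\end{lemma}

\noindent \textbf{Proof.} The numbers $\omega(p_K)$ increase to a limit $m$, which is positive by (\ref{qp}). By (\ref{cs}), the limit
\begin{equation*}
\omega'(T)=\frac1m\lim_{K\to\infty}\omega(p_KTp_K)
\end{equation*}
exists for every bounded operator $T$ on $\cH'$. It defines a state. This state is tight, as $\omega'(p_K)=\omega(p_K)/m$.

Let $s\in S$, let $r_K=U_sp_KU_s^*$ and let $K^+=(\sqrt K+1)^2$. Then $r_K$ is the spectral projection of $X_{s^{-1}}$ for the interval $[0,K]$, so $r_K\leq p_{K^+}$ by (C). The invariance of $\omega$ gives
\begin{equation*}
\omega(p_{K^+}-r_K)=\omega(p_{K^+})-\omega(p_K)\to0
\end{equation*}
and
\begin{equation*}
\omega(p_KU_s^*TU_sp_K)=\omega(r_KTr_K).
\end{equation*}
By (\ref{cs}), the last expression has the same limit as $\omega(p_{K^+}Tp_{K^+})$. Hence $\omega'(U_s^*TU_s)=\omega'(T)$. $\square$

\bigskip

The operator $B$ need not be positive. It does, however, become positive after averaging.

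\begin{lemma}
\label{positive} Every tight invariant state $\omega$ on $\cH'$ satisfies $\omega(B)\geq2$.
\end{lemma}

\noindent \textbf{Proof.} We have to show that $\mathrm{Re}\,\omega(\zeta^*\xi)\geq0$. For $N\geq1$ let
\begin{equation*}
M=\frac14\sum_{s\in S}\Ad(s)\quad\text{and}\quad A_N=\left(\frac{1+M}{2}\right)^N .
\end{equation*}
Then $M$ is a self-adjoint contraction and $0\leq A_N\leq1$. Since $A_N$ is a convex combination of the operators $\Ad(w)$, fact (B) gives
\begin{equation}
\omega(\zeta^*\xi)=\omega(\zeta^*A_N\xi).  \label{average}
\end{equation}

For $s\in S$ we have
\begin{equation*}
(\Ad(s)-1)(\Ad(s)-1)^*=2-\Ad(s)-\Ad(s^{-1})\leq4(1-M).
\end{equation*}
Also, $(1-t)\left(\frac{1+t}{2}\right)^{2N}\leq1/N$ for $-1\leq t\leq1$. It follows that
\begin{equation*}
\Vert A_N(\Ad(s)-1)\Vert\leq2/\sqrt N .
\end{equation*}
On the range of $p_K$, the operators $R_a\Delta_c^{-1/2}$ and $R_b\Delta_c^{-1/2}$ have norm at most $\sqrt K$. So (\ref{Z}) yields
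\begin{equation*}
\Vert A_N(\zeta-\xi)p_K\Vert\leq4\sqrt{K/N}.
\end{equation*}
Thus $p_K\zeta^*A_N\xi p_K$ is within $4\sqrt{K/N}$ of the positive operator $p_K\xi^*A_N\xi p_K$. Combining this with (\ref{average}), (\ref{cs}) and (A), we get
\begin{equation*}
\mathrm{Re}\,\omega(\zeta^*\xi)\geq-4\sqrt{K/N}-10\,\omega(1-p_K)^{1/2}.
\end{equation*}
Now let $N\to\infty$ and then $K\to\infty$. $\square$

\bigskip

\begin{lemma}
\label{nostate} There is no tight invariant state on $\cH'$.
\end{lemma}

\noindent \textbf{Proof.} Suppose that $\omega$ is such a state. For $K\geq1$ and $x\geq0$ let
\begin{equation*}
h_K(x)=\frac{Kx}{K+x},\quad g_K(x)=\frac{K}{K+x},\quad e_K(x)=\frac{K(8x+2)}{(K+x)^2}.
\end{equation*}
For all $x,y\geq0$ we have
\begin{equation*}
h_K(y)-h_K(x)=g_K(x)^2(y-x)-\frac{K^2(y-x)^2}{(K+x)^2(K+y)}.
\end{equation*}
If $|\sqrt y-\sqrt x|\leq1$, then $(y-x)^2\leq(2\sqrt x+1)^2\leq8x+2$, so the last fraction is at most $e_K(x)$. By (C), this gives
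\begin{equation*}
U_s^*h_K(X)U_s-h_K(X)\geq g_K(X)(X_s-X)g_K(X)-e_K(X)
\end{equation*}
as quadratic forms on $\cP'$. We sum over $s\in S$ and use (D). All operators in the resulting inequality are bounded, so it holds on $\cH'$ and we may apply $\omega$. The left hand side contributes zero by invariance. Therefore
\begin{equation}
\omega\big(g_K(X)Bg_K(X)\big)\leq4\,\omega\big(e_K(X)\big).  \label{lyap}
\end{equation}

The functions $e_K$ and $(1-g_K)^2$ take values in $[0,4]$. As $K\to\infty$, they tend to zero uniformly on bounded intervals. By tightness,
\begin{equation*}
\omega\big(e_K(X)\big)\to0\quad\text{and}\quad\omega\big((1-g_K(X))^2\big)\to0 .
\end{equation*}
By the second limit and the Cauchy--Schwarz inequality, the left hand side of (\ref{lyap}) tends to $\omega(B)$. So $\omega(B)\leq0$, which contradicts Lemma \ref{positive}. $\square$

\bigskip

Putting the three lemmas together, we obtain a statement about a single group, with universal constants.

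\begin{theorem}
\label{dominant} For every $\delta>0$ there exists $\eta>0$ with the following property. Let $G$ be a compact Lie group, let $\cK$ be a Hilbert space and let $V_a,V_b$ be unitary operators on $\cK$. If a unit vector $f\in L^2(G^3)\otimes\cK$ satisfies
\begin{equation*}
\Vert(U_s\otimes V_s)f-f\Vert\leq\eta\qquad(s=a,b),
\end{equation*}
then $\Vert(q\otimes1)f\Vert^2\leq\delta$.
\end{theorem}

\noindent \textbf{Proof.} Assume the contrary. For each $k$ take a counterexample with $\eta=1/k$, with group $G_k$ and vector $f_k$. For a bounded operator $T$ on $\cH=\bigoplus_kL^2(G_k^3)$ let $T_k$ be its compression to the $k$-th summand. Let
\begin{equation*}
\omega(T)=\lim_k\,\langle(T_k\otimes1)f_k,f_k\rangle,
\end{equation*}
where the limit is taken along a non-principal ultrafilter. This is a state on $\cH$ with $\omega(q)\geq\delta$. It is invariant, because
\begin{equation*}
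U_s^*T_kU_s\otimes1=(U_s\otimes V_s)^*(T_k\otimes1)(U_s\otimes V_s)
\end{equation*}
and $U_s\otimes V_s$ moves $f_k$ by at most $1/k$. Lemmas \ref{tight} and \ref{nostate} show that no such state exists. $\square$

\section{Spectral gap \label{gapsec}}

We now prove Theorem \ref{main}, in a more general form. Let $G$ be any compact group and write $U_{ij}f=f\circ N_{ij}$. Let $\cH_n(G)$ be the orthogonal complement in $L^2(G^n)$ of the functions that factor through $(G/G^0)^n$. It is invariant under the $U_{ij}$ and their inverses. If $G$ is connected, then $\cH_n(G)=L^2_0(G^n)$.

From now on, $\eta$ denotes the constant that Theorem \ref{dominant} provides for $\delta=1/5$.

\begin{lemma}
\label{three} Let $G$ be a compact group and let $V_{ij}$, where $1\leq i\neq j\leq3$, be unitary operators on a Hilbert space $\cK$. Then every $f\in\cH_3(G)\otimes\cK$ satisfies
\begin{equation*}
\sum_{i\neq j}\Vert(U_{ij}\otimes V_{ij})f-f\Vert^2\geq\eta^2\Vert f\Vert^2 .
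\end{equation*}
\end{lemma}

\noindent \textbf{Proof.} First let $G$ be a Lie group, and suppose that the inequality fails for a unit vector $f$. Then each $U_{ij}\otimes V_{ij}$, and hence also its inverse, moves $f$ by less than $\eta$. Let $q_i$ be the projection onto the sum of the blocks on which the $i$-th coordinate is dominant. Theorem \ref{dominant}, with the $i$-th coordinate in the role of $c$, gives $\Vert(q_i\otimes1)f\Vert^2\leq1/5$ for $i=1,2,3$. Now $\cH_3(G)$ is the sum of the blocks on which some Laplacian is non-zero, and on each of them some coordinate is dominant. So $\Vert f\Vert^2\leq3/5$, a contradiction.

In general, $G$ is the inverse limit of its Lie quotients $H$, and $G^0$ maps onto $H^0$ for each of them. Hence the spaces $\cH_3(H)$ form a directed family of subspaces of $\cH_3(G)$ with dense union. The inequality passes to the closure. $\square$

\bigskip

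\begin{theorem}
\label{general} Let $G$ be a compact group, let $n\geq3$ and let $V_{ij}$, where $1\leq i\neq j\leq n$, be unitary operators on a Hilbert space $\cK$. Then every $f\in\cH_n(G)\otimes\cK$ satisfies
\begin{equation*}
\frac{1}{n(n-1)}\sum_{i\neq j}\Vert(U_{ij}\otimes V_{ij})f-f\Vert^2\geq\frac{\eta^2}{2n}\Vert f\Vert^2 .
\end{equation*}
\end{theorem}

\noindent \textbf{Proof.} Let $\Pi_i$ be the operator on $L^2(G^n)\otimes\cK$ that averages the $i$-th coordinate over the cosets of $G^0$. The $\Pi_i$ are commuting projections. So $f$ is the orthogonal sum of the vectors
\begin{equation*}
f_J=\prod_{i\in J}(1-\Pi_i)\prod_{i\notin J}\Pi_i\,f\qquad(J\subseteq\{1,\ldots,n\}),
\end{equation*}
and $f_\emptyset=0$ by assumption.

Let $I$ be a set of three indices and let $\Pi_I=\prod_{i\in I}\Pi_i$. For $i,j\in I$ this projection commutes with $U_{ij}\otimes V_{ij}$. Let us apply Lemma \ref{three} to $(1-\Pi_I)f$, absorbing the coordinates outside $I$ into $\cK$. We get
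\begin{equation*}
\sum_{i,j\in I,\ i\neq j}\Vert(U_{ij}\otimes V_{ij})f-f\Vert^2\geq\eta^2\Vert(1-\Pi_I)f\Vert^2=\eta^2\sum_{J\cap I\neq\emptyset}\Vert f_J\Vert^2 .
\end{equation*}
Now average over $I$. The left hand side becomes six times the left hand side in the theorem. A non-empty set $J$ meets at least a $3/n$ proportion of the sets $I$, so the right hand side becomes at least $3\eta^2\Vert f\Vert^2/n$. $\square$

\bigskip

\noindent \textbf{Proof of Theorem \ref{main}.} Take $\cK=\mathbb C$ and $V_{ij}=1$ in Theorem \ref{general}, and let $\varepsilon=\eta^2/2$. For the character variety, restrict to the functions that are invariant under simultaneous conjugation. $\square$

\bigskip

\noindent \textbf{Remark.} Theorem \ref{general} also describes the ergodic components in the disconnected case. For every compact group $G$ and every $n\geq3$, the $\Aut(F_n)$-invariant functions in $L^2(G^n)$ factor through $(G/G^0)^n$. So if $G$ is a Lie group, then the ergodic components are the preimages of the $\Aut(F_n)$-orbits in the finite set $(G/G^0)^n$.

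\section{Applications \label{appsec}}

We start with invariant means, where the passage from a spectral gap to uniqueness is standard (see \cite{rosenblatt}). Then we turn to random walks.

\bigskip

\noindent \textbf{Proof of Corollary \ref{mean}.} Let $m$ be an invariant mean. By Day's convexity argument, $m$ is the weak$^*$ limit of a net of probability densities $\varphi_\alpha$ with $\Vert U_{ij}\varphi_\alpha-\varphi_\alpha\Vert_1\to0$ for all $i\neq j$. The unit vectors $f_\alpha=\sqrt{\varphi_\alpha}$ satisfy
\begin{equation*}
\Vert U_{ij}f_\alpha-f_\alpha\Vert^2\leq\Vert U_{ij}\varphi_\alpha-\varphi_\alpha\Vert_1\to0 .
\end{equation*}
By Theorem \ref{main}, their distance from the constants tends to zero. As they are non-negative, $f_\alpha\to1$ in $L^2$. Hence $\varphi_\alpha\to1$ in $L^1$, and $m$ is the Haar integral. $\square$

\bigskip

Applying Nielsen transformations at random is the product replacement algorithm of \cite{celler}. We consider its lazy version, with Markov operator
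\begin{equation*}
P=\frac12+\frac{1}{4n(n-1)}\sum_{i\neq j}(U_{ij}+U_{ij}^{-1}).
\end{equation*}
Three coordinates are enough for it to mix at a rate that does not depend on the group.

\begin{proposition}
Let $G$ be a compact connected group, let $n\geq3$ and let $f\in L^2_0(G^n)$. Then $\Vert P^tf\Vert\leq e^{-\varepsilon t/(4n)}\Vert f\Vert$ for all integers $t\geq0$. Moreover, $P^tf(x)=o(e^{-\varepsilon t/(8n)})$ as $t\to\infty$, for almost every $x\in G^n$.
\end{proposition}

\noindent \textbf{Proof.} The operator $P$ is self-adjoint and positive semidefinite, and
\begin{equation*}
\langle(1-P)f,f\rangle=\frac{1}{4n(n-1)}\sum_{i\neq j}\Vert U_{ij}f-f\Vert^2\geq\frac{\varepsilon}{4n}\Vert f\Vert^2 .
\end{equation*}
This gives the first claim. It follows that $\sum_te^{\varepsilon t/(4n)}|P^tf|^2$ is integrable. So its terms tend to zero almost everywhere. $\square$

\bigskip

A variant of the algorithm \cite{lgm} keeps an extra element $z$, the accumulator, which is multiplied by the current generators but never acts on them. If the generators are frozen, then $z$ performs the random walk of \cite{gjs}, whose spectral gap is conjectural. If they move, there is a gap.

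\begin{proposition}
\label{accumulator} Let $G$ be a compact connected group and write the points of $G^4$ as $(a,b,c,z)$. Let $\Sigma$ consist of the six transformations $N_{ij}$ of the first three coordinates, together with $z\mapsto az$ and $z\mapsto bz$. Then for every $f\in L^2_0(G^4)$ we have
\begin{equation*}
\sum_{\sigma\in\Sigma}\Vert f\circ\sigma-f\Vert^2\geq\eta^2\Vert f\Vert^2 .
\end{equation*}
\end{proposition}

\noindent \textbf{Proof.} As in Lemma \ref{three}, we may assume that $G$ is a Lie group. Suppose that the inequality fails for a unit vector $f$. For each of the four coordinates $x$ there are two other coordinates $y,y'$ such that $x\mapsto yx$ and $x\mapsto y'x$ belong to $\Sigma$. Apply Theorem \ref{dominant} to the coordinates $(y,y',x)$, with $\cK$ the $L^2$-space of the remaining one. It shows that the part of $f$ on which $\Delta_x$ is positive and maximal among the four Laplacians has squared norm at most $1/5$. Summing over $x$ gives $\Vert f\Vert^2\leq4/5$, a contradiction. $\square$

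\end{document}
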